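\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}
\title[The Deligne-Simpson problem over a finite field]{Plane curves and the
Deligne-Simpson problem for three matrices over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which triples of conjugacy classes in $\GL_n(\F_q)$ contain an
absolutely irreducible triple of matrices with product equal to the identity,
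for all $n$ and all $q$ beyond an absolute constant. The answer is the same
condition on Kac-Moody roots as over the complex numbers. We deduce a sharp rank
condition for one class to lie in the product of two others. The proof uses
determinantal representations of plane curves, Cremona transformations, and a
theorem of Nagy, Pach and Tomon on coverings by hyperplanes.
\end{abstract}
\maketitle

\section{Introduction}
Given conjugacy classes $C_1,C_2,C_3$ in a general linear group, can one solve
\begin{equation}\label{eq1}
A_1A_2A_3=1
\end{equation}
with $A_i\in C_i$, and can one do so with matrices which have no common invariant
subspace? The second question is the Deligne-Simpson problem. Over $\C$, and for
any number of classes, an answer was conjectured by Crawley-Boevey \cite{CB}.
Crawley-Boevey and Shaw \cite{CBS} proved that his condition is sufficient, and
Crawley-Boevey and Hubery \cite{CBH} and Shu \cite{Shu} that it is necessary.
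In this paper we solve the problem for three classes in the finite group
$\GL_n(\F_q)$, for every $n$ and all but finitely many $q$.

We use the notation of \cite{CB}. Let $K$ be an algebraic closure of $\F_q$, and
let $\xi_{i1},\dots,\xi_{i,w_i}\in K^*$ be the roots, with multiplicity, of the
minimal polynomial of $A_i\in C_i$. Let $\Gamma_w$ be the star-shaped graph with
central vertex $0$ and arms $[i,1],\dots,[i,w_i-1]$ for $i=1,2,3$, and let $I$ be
its vertex set. The classes are determined by $\xi$ and their \emph{dimension
vector} $\alpha\in\N^I$, where
\[
\alpha_0=n,\qquad \alpha_{ij}=\rank (A_i-\xi_{i1}1)\cdots(A_i-\xi_{ij}1).
\]
The lattice $\Z^I$, with basis $\epsilon_v$ and the symmetric form $(-,-)$ given
by the Cartan matrix of $\Gamma_w$, contains the root system of a Kac-Moody Lie
algebra. We denote its simple reflections by $s_v$. For $\beta\in\Z^I$ we set
$\beta_{i0}=\beta_0$, $\beta_{i,w_i}=0$ and
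\[
m_{ij}(\beta)=\beta_{i,j-1}-\beta_{ij},\qquad
\xi^{[\beta]}=\prod_{i,j}\xi_{ij}^{m_{ij}(\beta)},\qquad
p(\beta)=1-\tfrac12(\beta,\beta).
\]
Let $\Sigma_\xi$ be the set of positive roots $\alpha$ such that
$\xi^{[\alpha]}=1$, and $p(\alpha)>p(\beta)+p(\gamma)+\cdots$ whenever
$\alpha=\beta+\gamma+\cdots$ is a sum of two or more positive roots with
$\xi^{[\beta]}=\xi^{[\gamma]}=\dots=1$. Our main result is as follows.

\begin{thm}\label{t:main}
There is an absolute constant $q_0$ such that for all $q\ge q_0$, all $n$, and all
conjugacy classes $C_1,C_2,C_3$ in $\GL_n(\F_q)$, the following are equivalent.

\textup{(i)} There is an absolutely irreducible solution to \eqref{eq1} with
$A_i\in C_i$.

\textup{(ii)} There is an irreducible solution in the conjugacy classes of
$\GL_n(K)$ which contain the $C_i$.

\textup{(iii)} $\alpha\in\Sigma_\xi$.
\end{thm}

The classes need not be semisimple, and their eigenvalues need not be generic or
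lie in $\F_q$. As an application, let $r(C)$ be the minimum of
$\rank(A-\lambda1)$ for $A\in C$ and $\lambda\in K$. The following may be viewed as
a converse to Scott's inequality \cite{Scott}.

\begin{thm}\label{t:product}
Let $q\ge q_0$, and let $C_1,C_2,C_3$ be conjugacy classes in $\GL_n(\F_q)$ whose
determinants have product $1$. If
\[
r(C_1)+r(C_2)+r(C_3)\ge 2n,
\]
then $1\in C_1C_2C_3$. If the inequality is strict, there is an absolutely
irreducible solution to \eqref{eq1} with $A_i\in C_i$.
\end{thm}

One cannot replace $2n$ by $2n-1$. Namely, let $C_1=C_2$ consist of involutions
with $r=n/2$. Every element of $C_1C_2$ is conjugate to its inverse, and for
$n\ge4$ this fails for some classes with $r=n-1$ and determinant $1$.

Products of classes in $\GL_n(\F_q)$ have been studied by matrix calculations, as
in Lev's work on cyclic classes \cite{Lev}, and by character estimates, such as
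those of Larsen and Tiep \cite{LT}. The main difficulty in Theorem~\ref{t:main} is
that $q_0$ must not depend on $n$, so that the Lang-Weil estimates are of no use.
Instead we attach to a solution the plane curve
\begin{equation}\label{e:curve}
\det(x1+yA_3+zA_3A_1)=0.
\end{equation}
It meets the sides of the triangle $xyz=0$ at the eigenvalues of the $A_i$, with
singularities dictated by their Jordan forms. We show that the linear system of
such curves has a geometrically integral member over $\F_q$, and we recover the
matrices from a line bundle on it. For example, if $n=3$ and each class has
distinct eigenvalues, then $\Gamma_w$ is of type $\tilde E_6$ and the curves form
the pencil of cubics through nine points. At most eight of these, besides the
triangle, are not integral.

The use of such curves for products of matrices goes back at least to Speyer
\cite{Speyer}, and Rains \cite{Rains} relates problems of Deligne-Simpson type to
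sheaves on anticanonical rational surfaces. The geometry of these surfaces in
Section~\ref{s:cremona} follows Looijenga \cite{Looijenga} and Harbourne
\cite{Harbourne}. The new step is Theorem~\ref{t:bertini}, a Bertini theorem over
$\F_q$ which is uniform in the surface and in the linear system. By contrast, the
theorem of Charles and Poonen \cite{CP} concerns hypersurfaces of sufficiently
large degree. We do not treat more than three classes, and we have not tried to
determine the best value of $q_0$. The value given by our proof is very large.

In Section~\ref{s:lift} we prove that (iii) is necessary and deal with real roots.
Sections~\ref{s:curves} and~\ref{s:cremona} pass from matrices to curves.
Sections~\ref{s:components} and~\ref{s:cover} contain the estimates, and the main
theorems are proved in Section~\ref{s:proofs}.

\section{Lifting and the rigid case}\label{s:lift}
In this section $q$ is arbitrary.

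\begin{lem}\label{l:tangent}
If $(A_i)$ and $(A'_i)$ are solutions to \eqref{eq1}, then the cokernel of the
linear map
\[
(Y_1,Y_2,Y_3)\mapsto\sum_i A_1\cdots A_{i-1}(A_iY_i-Y_iA'_i)A'_{i+1}\cdots A'_3
\]
is dual to the space of matrices $\Phi$ with $\Phi A_i=A'_i\Phi$ for all $i$.
\end{lem}

\begin{proof}
The form $\tr(\Phi\,-)$ vanishes on the image if and only if
$\Phi_iA_i=A'_i\Phi_i$ for all $i$, where
$\Phi_i=A'_{i+1}\cdots A'_3\Phi A_1\cdots A_{i-1}$. If $\Phi A_j=A'_j\Phi$ for all
$j<i$, then $\Phi_i=(A'_i)^{-1}\Phi$. The assertion follows by taking $i=1,2,3$ in turn.
\end{proof}

\begin{lem}\label{l:nec}
If there is an irreducible solution over $K$, then $\alpha\in\Sigma_\xi$.
\end{lem}

\begin{proof}
Let $W$ be the ring of Witt vectors of $K$ and $\tilde\xi$ the Teichm\"uller lift
of $\xi$. Since this lift is an injective homomorphism,
$\Sigma_{\tilde\xi}=\Sigma_\xi$ and $\tilde\xi^{[\alpha]}=1$. Let $X_i$ be the
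$W$-scheme of pairs consisting of a flag $V_0\supseteq\dots\supseteq V_{w_i}=0$ of
summands of $W^n$ of ranks $\alpha_{ij}$, and a matrix $A$ with
$(A-\tilde\xi_{ij}1)V_{j-1}\subseteq V_j$. It is an affine bundle over a flag
scheme, so it is smooth. Multiplication defines a morphism
$X_1\times X_2\times X_3\to\SL_n$.

The given solution, with the flags of images of the partial products, is a
$K$-point of the source. By Lemma~\ref{l:tangent} and Schur's Lemma the
differential is surjective there, so the point lifts to a solution over $W$. For
this solution the partial products have rank at most $\alpha_{ij}$ because of the
flags, and at least $\alpha_{ij}$ by reduction to $K$. It is absolutely
irreducible, since its reduction generates $M_n(K)$. Embedding the field generated
by its entries and $\tilde\xi$ in $\C$, we obtain an irreducible complex solution.
By \cite[Theorem 1.1]{CBH} this implies that $\alpha\in\Sigma_{\tilde\xi}$.
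\end{proof}

\begin{lem}\label{l:rigid}
If $\alpha\in\Sigma_\xi$ is a real root, there is an absolutely irreducible
solution with $A_i\in C_i$.
\end{lem}

\begin{proof}
In this case \cite[\S4]{CB} shows, over any algebraically closed field, that
there is an irreducible solution, unique up to simultaneous conjugacy. The
solution over $K$ is therefore conjugate to its Frobenius twist, and by Lang's
Theorem it has a conjugate with entries in $\F_q$.
\end{proof}

\section{From curves to matrices}\label{s:curves}
Let $L_1,L_2,L_3$ be the lines $x=0$, $y=0$, $z=0$ in $\PP^2$, with coordinates
$t_1=-y/z$, $t_2=-z/x$, $t_3=-x/y$. For each $i$, and for $j=1,\dots,w_i$ in turn,
blow up the point $t_i=\xi_{ij}$ of the strict transform of $L_i$. This gives a
surface $\pi:Y\to\PP^2$. Let $H$ be the pullback of the class of a line, and
$E_{ij}$ the total transforms of the exceptional curves. The strict transform
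$D_i$ of $L_i$ has class $H-\sum_jE_{ij}$, and $D=D_1+D_2+D_3$ is an anticanonical
divisor.

Curves and divisors are taken over $K$ unless we say otherwise. Note however that
$\pi$ is defined over $\F_q$, for one can first blow up all distinct roots of the
minimal polynomials, then all repeated roots, and so on.

We identify $\Z^I$ with the sublattice of $\Pic Y$ orthogonal to $D_1,D_2,D_3$, via
\[
\epsilon_0=H-E_{11}-E_{21}-E_{31},\qquad \epsilon_{ij}=E_{ij}-E_{i,j+1}.
\]
Then $\beta=\beta_0H-\sum m_{ij}(\beta)E_{ij}$, the intersection form is
$\beta\cdot\gamma=-(\beta,\gamma)$, and $p(\beta)$ is the arithmetic genus. By the
theorem of Menelaus, $\OO_D(\beta)$ is trivial if and only if $\xi^{[\beta]}=1$.

We call an effective divisor \emph{interior} if it is disjoint from $D$. An
integral interior curve is either contracted by $\pi$, with class $E_{ij}-E_{il}$
for some $j<l$, or it has $\beta_0>0$ and all $m_{ij}(\beta)\ge0$. Thus interior
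divisors have classes in $\N^I$, and they satisfy $\xi^{[\beta]}=1$.

Let $\HH_\beta$ be the set of interior divisors of class $\beta$. If it is
nonempty, we identify it with the set of sections of $\OO(\beta)$ having a fixed
nonzero restriction to $D$. This is an affine space with direction
$H^0(\beta-D)$. If it contains an integral curve $B$, then
$H^0(\beta-D)\cong H^0(\omega_B)$, so $\dim\HH_\beta=p(\beta)$.

The number $m_{ij}(\alpha)$ counts the Jordan blocks of $A_i$ with eigenvalue
$\xi_{ij}$ and size at least $|\{l\le j:\xi_{il}=\xi_{ij}\}|$. Thus the divisor
$\alpha$ is Galois invariant, and $\HH_\alpha$ is defined over $\F_q$.

\begin{thm}\label{t:triple}
If $q\ge5$ and $C\in\HH_\alpha(\F_q)$ is geometrically integral, then there is an
absolutely irreducible solution to \eqref{eq1} with $A_i\in C_i$, whose curve
\eqref{e:curve} is $\pi(C)$.
\end{thm}

\begin{proof}
The normalization $\tilde C$ has a line bundle $\mathcal L$ over $\F_q$ with
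$H^0(\mathcal L)=H^1(\mathcal L)=0$. In genus $0$ take $\OO(-1)$. In genus $1$ take
a nontrivial bundle of degree $0$, which exists by the Hasse bound. In genus at
least $2$ such a bundle exists for all $q\ge4$, by a theorem of Ballet and
Le~Brigand \cite[Theorem 11]{BL}.

Let $\mathcal G$ be the direct image of $\mathcal L$ on $\PP^2$. It has no
cohomology, and it is torsion-free of rank one on the curve $\pi(C)$, which has
degree $n$. Such a sheaf has a resolution, defined over $\F_q$,
\[
0\to\OO(-2)^n\xrightarrow{\,xB_1+yB_2+zB_3\,}\OO(-1)^n\to\mathcal G\to0,
\]
whose determinant is an equation for $\pi(C)$, see \cite[\S1]{Beauville}. The
curve misses the vertices of the triangle, so the $B_i$ are invertible. Then
\[
A_1=B_2^{-1}B_3,\qquad A_2=B_3^{-1}B_1,\qquad A_3=B_1^{-1}B_2
\]
is a solution to \eqref{eq1}. It is absolutely irreducible, because a proper
nonzero invariant subspace would give a factorization of the determinant.

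The restriction of $\mathcal G$ to $L_i$ is the cokernel of $A_i-t_i1$. Let
$\mathfrak a\subset\OO_{\PP^2}$ be the ideal of the subscheme of $L_i$ defined by
$\prod_{l\le j}(t_i-\xi_{il})$. Then $\mathcal G/\mathfrak a\mathcal G$ is the
cokernel of $\prod_{l\le j}(A_i-\xi_{il}1)$. On the other hand
$\mathfrak a\OO_Y=\OO(-E_{i1}-\dots-E_{ij})$, and $\tilde C\to\PP^2$ is finite, so
$\mathcal G/\mathfrak a\mathcal G$ has length
$C\cdot(E_{i1}+\dots+E_{ij})=n-\alpha_{ij}$. Thus $A_i\in C_i$.
\end{proof}

We record two facts about $Y$. By adjunction, an integral curve not contained in
$D$ has self-intersection at least $-2$. Also, if $L$ is nef and $L^2>0$, then
\begin{equation}\label{e:vanish}
H^1(L-D)=0,\qquad h^0(L-D)=1+\tfrac12L\cdot(L-D).
\end{equation}
This holds in any characteristic. Indeed $L$ is effective by Riemann-Roch and
numerically connected by the Hodge Index Theorem, so $h^0(\OO_L)=1$. Since
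$H^1(\OO_Y)=0$ we have $H^1(-L)=0$, and \eqref{e:vanish} follows by duality.

\section{Cremona transformations}\label{s:cremona}
By a \emph{marking} we mean a presentation of $(Y,D)$ over $K$ as a blow-up of the
kind above, with the same $w$ but possibly other $\xi_{ij}$. Each marking gives
classes $H$, $E_{ij}$ and $\epsilon_v$.

\begin{lem}\label{l:marking}
For any marking and any $v\in I$, either $\epsilon_v$ is the class of an integral
interior curve, or the reflection in $\epsilon_v$ sends the classes $H,E_{ij}$ to
those of another marking.
\end{lem}

\begin{proof}
Let $v=[i,j]$. If the $j$th and $(j+1)$st points on $L_i$ have the same coordinate,
then $\epsilon_v$ is a contracted curve. Otherwise the two blow-ups commute.
Let $v=0$. If the first points on the three sides are collinear, then $\epsilon_0$
is the strict transform of the line through them. Otherwise the quadratic
transformation centred at these points sends the triangle to a triangle, and gives
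the required marking.
\end{proof}

\begin{lem}\label{l:root}
The class $\beta$ of an integral interior curve is a positive root.
\end{lem}

\begin{proof}
In every marking $\beta$ lies in $\N^I$ and has connected support. We use induction
on its height. If $\beta\cdot\epsilon_v\ge0$ for all $v$, then $\beta$ is in the
fundamental region, so it is a root. Suppose that $\beta\cdot\epsilon_v<0$. If
$\epsilon_v$ is the class of an integral curve, then $\beta=\epsilon_v$. Otherwise
Lemma~\ref{l:marking} gives a marking in which the coordinates of $\beta$ are those
of $s_v(\beta)$, and the height is smaller.
\end{proof}

\begin{thm}\label{t:general}
Let $\alpha\in\Sigma_\xi$ be an imaginary root.

\textup{(i)} There is a marking with $\alpha\cdot\epsilon_v\ge0$ for all $v$, and
$\alpha$ is nef.

\textup{(ii)} $\HH_\alpha$ is nonempty of dimension $p(\alpha)$, and its general
member is integral.
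\end{thm}

\begin{proof}
(i) Suppose that $\alpha\cdot\epsilon_v<0$ in a marking obtained from the original
one by reflections. If $\epsilon_v$ were the class of an interior curve, then
$\alpha=s_v(\alpha)+\epsilon_v+\dots+\epsilon_v$ would contradict
$\alpha\in\Sigma_\xi$, since $s_v(\alpha)$ is a positive root with
$p(s_v(\alpha))=p(\alpha)$. Thus we can change the marking and lower the height of
$\alpha$. A positive imaginary root remains positive, so this process stops.

In the final marking put $N=\alpha\cdot H$ and $m_{ij}=\alpha\cdot E_{ij}$. Then
$m_{i1}\ge m_{i2}\ge\dots\ge0$ and $N\ge\sum_im_{i1}$. Thus $\alpha$ is nonnegative
on the $D_i$ and on all contracted curves. It is nonnegative on all other curves
because
\[
\alpha=\Bigl(N-\sum_im_{i1}\Bigr)H+\sum_im_{i1}D_i+\sum_{i,j}(m_{i1}-m_{ij})E_{ij}.
\]

(ii) If $\alpha^2>0$, a trivialization of $\OO_D(\alpha)$ extends to a section on
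$Y$ by \eqref{e:vanish}. If $\alpha^2=0$, then in the final marking
$\alpha=m\delta$, where $\delta$ is the minimal imaginary root of a subgraph of
type $\tilde E_6$, $\tilde E_7$ or $\tilde E_8$. Since $\alpha\in\Sigma_\xi$, the
bundle $\OO_D(\delta)$ has order exactly $m$. Contract the $E_{ij}$ with
$m_{ij}=0$. The components of $D$ now have self-intersections $(-2,-2,-2)$,
$(-1,-3,-3)$ or $(-1,-2,-5)$. Contracting none, one or two of them, we reach a pair
$(Y',D')$ such that $\delta$ is the pullback of $D'$. For $0<j<m$ the bundle
$\OO_{D'}(jD')$ is nontrivial of multidegree zero, so it has no cohomology. Hence
$H^1(Y',(m-1)D')=0$, and a trivialization of $\OO_{D'}(mD')$ extends to $Y'$.

In both cases $\HH_\alpha$ is nonempty, and $\dim\HH_\alpha\ge p(\alpha)$ by
Riemann-Roch. The members which are sums of two or more integral curves, of given
classes $\beta,\gamma,\dots$, form a set of dimension at most
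$p(\beta)+p(\gamma)+\cdots$. By Lemma~\ref{l:root} this is less than $p(\alpha)$.
There are only finitely many such decompositions, so the general member is integral.
\end{proof}

\section{Curves with prescribed components}\label{s:components}
In this section $\alpha\in\Sigma_\xi$ and $\kappa=\alpha^2\ge12$. We write
$\HH=\HH_\alpha$ and $g=p(\alpha)=1+\kappa/2$, so that $h^0(\alpha-D)=g$ and
$h^0(\alpha)=g+1$. The \emph{degree} of a divisor $Z$ is $\deg Z=\alpha\cdot Z$.
The Hodge Index Theorem says that $Z^2\le(\deg Z)^2/\kappa$.

We use the marking of Theorem~\ref{t:general}(i), with $N$ and $m_{ij}$ as in its
proof. This marking need not be defined over $\F_q$, but it is used only for
numerical estimates. Let $\rho_i$ be the number of nonzero $m_{ij}$ on arm $i$, and
let $\rho=\sum\rho_i\le3N$.

For $1\le a_i\le\rho_i$, let $\Gamma_a$ be the subgraph consisting of the central
vertex and the first $a_i-1$ vertices of each arm $i$. Since
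$N\ge a_im_{i,a_i}+\rho_i-a_i$, we have
\[
\sum_{v\in\Gamma_a}\deg\epsilon_v=N-\sum_im_{i,a_i}
\ge N\Bigl(1-\sum_i\frac1{a_i}\Bigr)+\sum_i\frac{\rho_i-a_i}{a_i}.
\]
Consequently
\begin{equation}\label{e:arms}
\sum_{v\in\Gamma_a}\deg\epsilon_v\ge
\begin{cases}
\rho/6-3&\text{(if $\Gamma_a$ is extended Dynkin)}\\
N/42&\text{(if $\Gamma_a$ is neither Dynkin nor extended Dynkin).}
\end{cases}
\end{equation}
Applying this to the support of $\alpha$ gives
\begin{equation}\label{e:rho}
\kappa\ge N/42\ge\rho/126.
\end{equation}
Note that \eqref{e:rho} needs only $\kappa>0$.

Let $\RR$ be the set of integral curves which are components of members of $\HH$.
Their classes satisfy $0\le\beta\le\alpha$ in $\Z^I$. Put $T=\max(1,\rho/100)$, and
call a curve in $\RR$ \emph{small} if its degree is less than $T$.

\begin{lem}\label{l:classes}
\textup{(i)} There are at most $\rho$ small curves, and they have
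self-intersection $-2$.

\textup{(ii)} There is an absolute constant $c$ such that for $d\ge T$ the curves
of degree $d$ in $\RR$ lie in at most $c^d$ classes.
\end{lem}

\begin{proof}
(i) The class of a small curve is supported on the set $J$ of vertices $v$ in the
support of $\alpha$ with $\deg\epsilon_v<T$. This set contains no extended Dynkin
diagram. For $\rho\le100$ this is because $\alpha^\perp$ is negative definite. For
$\rho>100$ it follows from \eqref{e:arms}, as the diagram would have at most nine
vertices and $9\rho/100<\rho/6-3$. Thus $\Z^J$ is negative definite, and distinct
integral curves in a negative definite lattice are linearly independent.

(ii) The contracted curves have at most $\rho^2$ classes, and $\rho\le100d$. For
any other curve, the $m_{ij}(\beta)$ on arm $i$ are nonnegative, vanish for
$j>\rho_i$, and have sum $\beta_0\le N$. This allows at most $64^N$ classes, which
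suffices if $d\ge N/42$.

Suppose that $d<N/42$. Arranging the $m_{ij}(\beta)$ in decreasing order on each
arm gives a root $\beta'$ with $\deg\beta'\le d$. Its support is $\Gamma_a$, where
$a_i$ is the number of nonzero $m_{ij}(\beta)$ on arm $i$. By \eqref{e:arms} this
graph is Dynkin or extended Dynkin. In types $A$ and $D$ we have
$a_i\le\beta_0\le2$, so in every case $\sum a_i\le11$. There are at most
$(\rho+1)^{11}$ choices for the positions of the nonzero $m_{ij}(\beta)$. Given
these, $\beta$ lies in a finite or affine root system with at most $241$ roots
modulo $\delta$. Since $\deg\delta\ne0$, at most $241$ of its roots have degree $d$.
\end{proof}

\begin{lem}\label{l:clifford}
\textup{(i)} If $Z$ is effective, then $H^0(\alpha-D-Z)$ has codimension at least
$\min(g,\frac12\deg Z)$ in $H^0(\alpha-D)$.

\textup{(ii)} Suppose that $F$ is nef, $F^2=F\cdot D=0$ and $h^0(F)\ge2$. Then
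$\deg F\ge2$. If $\deg F=2$, then $\deg S\ge(\kappa/4-2)\,F\cdot S$ for every
integral curve $S$.
\end{lem}

\begin{proof}
(i) Choose an integral $C\in\HH$ which is not a component of $Z$. Restriction
embeds $H^0(\alpha-D-Z)$ in $H^0(\omega_C(-Z))$. If the latter is nonzero, it has
dimension at most $g-\frac12\deg Z$ by Clifford's Theorem, whose usual proof
applies to line bundles on an integral Gorenstein curve.

(ii) If $\deg F\le1$, then $\OO_C(F)$ has two independent sections, which is
impossible as $g>0$. Suppose that $\deg F=2$ and $j=F\cdot S>0$. Then $S$ is not
contained in $D$, so $S^2\ge-2$. The Gram determinant of $\alpha,F,S$ is
$4j\deg S-\kappa j^2-4S^2$, and it is nonnegative by the Hodge Index Theorem.
The inequality follows.
\end{proof}

\begin{lem}\label{l:prob}
There is an absolute constant $c'$ with the following property. If $\beta$ has
degree $d$, where $1\le d\le\kappa/2$, then the proportion of members of
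$\HH(\F_q)$ which have a component of class $\beta$ is at most $c'q^{-d/20}$.
\end{lem}

\begin{proof}
There are at most $q^{ep(\beta)}$ integral interior curves of class $\beta$ with
field of definition $\F_{q^e}$. A member of $\HH(\F_q)$ containing one of them
contains the sum $Z$ of its $e$ conjugates, so $ed\le\kappa$. The members
containing $Z$, if there are any, form an affine subspace with direction
$H^0(\alpha-D-Z)$. By Lemma~\ref{l:clifford}(i) the proportion is therefore at most
\[
\sum_{e\ge1}q^{e(p(\beta)-d/2)}.
\]
Now $p(\beta)\le1+d^2/(2\kappa)\le1+d/4$, which gives the result for $d\ge5$. If
$d\le4$ then $p(\beta)\le1$, and the sum again suffices unless $p(\beta)=1$ and
$d\le2$.

In that case Lemma~\ref{l:clifford}(ii) applies to $\beta$, so $d=2$. Any Galois
conjugate $\beta'$ satisfies $(\beta+\beta')^2\le16/\kappa<2$, so
$\beta\cdot\beta'=0$, and hence $\beta'=\beta$. Thus $Z$ has class $e\beta$. Let
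$e_0=\lfloor\kappa/4\rfloor-2\ge1$. For $e\le e_0$ the class $\alpha-e\beta$ is nef
with positive square, so $h^0(\alpha-D-e\beta)=g-2e$ by \eqref{e:vanish}. Since
$\beta$ moves, each further increase of $e$ lowers this dimension until it reaches
zero. The proportion is therefore at most
\[
\sum_{e=1}^{g-1}\bigl(q^{-\min(e,e_0)}+q^{e-g}\bigr)\le\frac2{q-1}+gq^{-e_0}.
\]
As $g\le2e_0+7$, this is at most an absolute constant times $1/q$.
\end{proof}

The number of small curves is not bounded in terms of $q$, so one cannot avoid
them by adding up probabilities. We show instead that they impose many independent
conditions. By a \emph{cluster} we mean either a small curve of positive degree, or
a connected component of the union of the curves of degree zero in $\RR$. An
integral curve of degree zero which meets a member of $\HH$ is contained in it.
Thus any integral curve which meets a cluster of degree zero, and is not part of
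it, has positive degree.

\begin{lem}\label{l:rank}
If $Z$ is the sum of the curves in $j$ distinct clusters, then $H^0(\alpha-D-Z)$
has codimension at least $j/2016-1$ in $H^0(\alpha-D)$.
\end{lem}

\begin{proof}
By Lemma~\ref{l:classes} and \eqref{e:rho} we have $j\le126\kappa$. If at least
half of the clusters have positive degree, use Lemma~\ref{l:clifford}(i).
Otherwise discard those of positive degree. Since
$h^0(\alpha-D-Z)\le h^0(\alpha-Z)$, it suffices to show that for $j$ clusters of
degree zero, the number $u=g+1-h^0(\alpha-Z)$ is at least $j/1008$.

This is clear if $h^0(\alpha-Z)\le1$. Otherwise write the system of members of
$|\alpha|$ containing $Z$ as $|M|+G$, where $G\ge Z$ is the fixed part. Thus $M$ is
nef and $h^0(M)=g+1-u$. If $M^2=0$, then $M=kF$ for a pencil $|F|$, and
$h^0(M)=k+1$.

Suppose first that $M^2=M\cdot D=0$. If $\deg F\ge3$ then $k\le\kappa/3$. If
$\deg F=2$ then $F\cdot G=2$, so Lemma~\ref{l:clifford}(ii) gives
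$\kappa-2k=\deg G\ge\kappa/4-2$. In either case $u=g-k\ge\kappa/8\ge j/1008$.

In all other cases
\[
h^0(M)\le\tfrac12(M^2+M\cdot D)+2.
\]
If $M^2=0$ this holds because $F\cdot D$ is positive and even. If $M^2>0$ it follows
from \eqref{e:vanish} and $h^0(\OO_D(M))\le M\cdot D+1$. Now a member of $|\alpha|$
which meets $D$ must contain it, so if $M\cdot D>0$ then $G\ge D+Z$. Hence in any case
\[
\kappa=M^2+M\cdot G+\deg G\ge M^2+M\cdot D+M\cdot Z+\deg G,
\]
and therefore $2u\ge M\cdot Z+\deg G$.

Members of $|\alpha|$ are connected, so each of our clusters either has positive
intersection with $M$, or meets a component $B$ of $G$ of degree $d$, where
$1\le d\le\kappa$. Suppose that $B$ meets curves $R_1,\dots,R_b$ from distinct
clusters. Then
\[
-2+b/2\le\Bigl(B+\tfrac12\sum R_l\Bigr)^2\le d^2/\kappa\le d,
\]
so $b\le6d$. It follows that $j\le M\cdot Z+6\deg G\le12u$.
\end{proof}

\section{Covering by affine subspaces}\label{s:cover}
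We need the following result, which is \cite[Lemmas 2.7 and 4.2]{NPT}.

\begin{thm}[Nagy, Pach and Tomon]\label{t:npt}
Let $\ell\ge5$ be prime. If a finite vector space over $\F_\ell$ is covered by $h$
affine hyperplanes, none of which can be omitted, then the linear forms defining
them span a space of dimension at most $h\log(2\log_2\ell)/\log\ell$.
\end{thm}

We also use Rado's Theorem \cite{Rado}: finitely many subsets of a vector space have
linearly independent representatives if, for all $j$, any $j$ of them span a space
of dimension at least $j$.

\begin{lem}\label{l:cover}
For each positive integer $m$, the following holds for all sufficiently large $q$.
Let $U_1,\dots,U_h$ be affine subspaces of $\F_q^g$, with $g$ and $h$ arbitrary.
Suppose that, for all $j$, the directions of any $j$ of them intersect in
codimension at least $j/m$. Then the proportion of points lying in no $U_i$ is at
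least $q^{-h/(q-1)}$.
\end{lem}

\begin{proof}
We first find one such point. Write $q=\ell^f$ with $\ell$ prime. Let $X$ be the
space of $\F_\ell$-linear forms on $\F_q^g$, and let $X_i$ consist of those which
are constant on $U_i$. Any $j$ of the $X_i$ span a space of dimension at least
$fj/m$. If $f\ge m$, there are independent forms $x_i\in X_i$, and hence a point at
which each $x_i$ differs from its value on $U_i$.

If $f<m$, then $\ell>q^{1/m}$ is large. Apply Rado's Theorem in $X^m$, taking as the
$i$th subset the union of the copies of $X_i$ in the $m$ summands. We obtain nonzero
forms $x_i\in X_i$ which can be partitioned into $m$ independent sets, so any $j$ of
them span a space of dimension at least $j/m$. Each $U_i$ lies in a level set of
$x_i$. If these hyperplanes covered the space, a minimal subcover would contradict
Theorem~\ref{t:npt}.

Now let $P$ be a point in no $U_i$. Choose affine functions $\F_q^g\to\F_q$, the
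$i$th of which vanishes on $U_i$ but not at $P$. Their product is a nonzero
polynomial function of degree at most $h$. By the formula for the minimum weight of
a generalized Reed-Muller code \cite{KLP}, such a function is nonzero at no fewer
than $q^{g-h/(q-1)}$ points.
\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}

\begin{thm}\label{t:bertini}
There is an absolute constant $q_0\ge10$ such that if $q\ge q_0$ and
$\alpha\in\Sigma_\xi$ is an imaginary root, then $\HH_\alpha(\F_q)$ contains a
geometrically integral curve. If $p(\alpha)=1$, it contains at least $q-8$ of them.
\end{thm}

\begin{proof}
Let $\kappa=\alpha^2$, and use the marking of Theorem~\ref{t:general}(i).

Suppose that $\kappa=0$. Then $\HH_\alpha$ is an affine line, and its members are
pairwise disjoint. By Lemma~\ref{l:root} and the definition of $\Sigma_\xi$, the
components of a non-integral member are real roots. Choosing one from each such
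member, we obtain pairwise orthogonal real roots for an extended Dynkin diagram with
at most nine vertices. Thus at most eight members are not integral.

Suppose that $0<\kappa<12$. By \eqref{e:rho}, both $N$ and $\rho$ are bounded, and
hence so is the number of $\beta$ with $0<\beta<\alpha$. The non-integral members lie
in the images of the multiplication maps
$\HH_\beta\times\HH_{\alpha-\beta}\to\HH_\alpha$. These are quadratic maps between
affine spaces of bounded dimension, and none is dominant. Their images therefore lie
in a hypersurface of bounded degree, which cannot contain $\HH_\alpha(\F_q)$ if $q$
exceeds that degree.

Suppose finally that $\kappa\ge12$. The Galois group permutes the clusters. For each
orbit, the members of $\HH_\alpha(\F_q)$ containing it form an affine subspace, which
we discard if it is empty. There are at most $\rho$ of these subspaces, and they are
proper by Theorem~\ref{t:general}(ii). By Lemma~\ref{l:rank} the directions of any
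$j\ge1$ of them intersect in codimension at least $\max(1,j/2016-1)\ge j/4032$. Thus,
by Lemma~\ref{l:cover}, for large $q$ the proportion of members with no small
component is at least
\[
q^{-\rho/(q-1)}\ge q^{-100T/(q-1)}\ge2^{-T}.
\]
If such a member is not integral, it has a component of degree $d$ with
$T\le d\le\kappa/2$. By Lemmas~\ref{l:classes} and~\ref{l:prob}, the proportion of
all members which have such a component is at most
\[
c'\sum_{d\ge T}\bigl(cq^{-1/20}\bigr)^d.
\]
Since $T\ge1$, this is less than $2^{-T}$ once $q$ exceeds an absolute constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Clearly (i) implies (ii), and (ii) implies (iii) by Lemma~\ref{l:nec}. That (iii)
implies (i) is Lemma~\ref{l:rigid} if $\alpha$ is real, and follows from
Theorems~\ref{t:bertini} and~\ref{t:triple} if $\alpha$ is imaginary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:product}]
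Order the $\xi_{ij}$ so that the $m_{ij}(\alpha)$ are nonincreasing on each arm. Then
$m_{i1}(\alpha)=n-r(C_i)$, so the hypotheses say that $\alpha$ is in the fundamental
region and $\xi^{[\alpha]}=1$. By Theorem~\ref{t:main} we may suppose that
$\alpha\notin\Sigma_\xi$.

The elements of the fundamental region which have a nontrivial decomposition into
positive roots with $p(\alpha)\le p(\beta)+p(\gamma)+\cdots$ are described by
\cite[Theorem 8.1]{CBmm}, with $\lambda=0$. One possibility there is that $\alpha$
takes the value $1$ at two adjacent vertices. This cannot happen here, as $\alpha$
decreases strictly along the arms. The others are $\alpha=m\delta$ and
$\alpha=m\delta+\epsilon_\infty$, where $m\ge2$, $\delta$ is the minimal imaginary
root of an extended Dynkin subgraph, and $\infty$ is a further vertex joined to an
extending vertex $e$. In both cases $(\alpha,\epsilon_0)=0$, that is,
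$\sum r(C_i)=2n$. It remains to find a solution in these two cases.

If $\alpha=m\delta$, then $C_i$ contains the direct sum of $m$ copies of a companion
matrix. The order $l$ of $\xi^{[\delta]}$ divides $m$, and $l\delta\in\Sigma_\xi$. Take
the direct sum of $m/l$ solutions of dimension vector $l\delta$.

Let $\alpha=m\delta+\epsilon_\infty$, so that $p(\alpha)=m$. Any decomposition of
$\alpha$ has one term of the form $\epsilon_\infty+\gamma$, with
$p(\epsilon_\infty+\gamma)=\gamma_e-\frac12(\gamma,\gamma)\le\gamma_e$, and its other
terms $\beta$ satisfy $p(\beta)\le\beta_e$. In a decomposition showing that
$\alpha\notin\Sigma_\xi$ all of these are equalities. Then $\gamma=k\delta$ with
$k<m$, and one of the other terms is $\delta$. Thus
$\xi^{[\delta]}=\xi^{[\epsilon_\infty]}=1$.

Say $\infty$ lies on the first arm. The last two $\xi_{1j}$ are then equal, say to
$\mu$. This eigenvalue is singled out by its Jordan blocks, so it lies in $\F_q$. Let
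$f_1$ be the minimal polynomial of $C_1$ divided by $t-\mu$, and let $f_2,f_3$ be the
minimal polynomials of $C_2,C_3$. Then $C_i$ is the class of the direct sum of $m$
copies of the companion matrix of $f_i$, except that in $C_1$ two Jordan blocks for
$\mu$, of size $b$ say, are replaced by blocks of sizes $b+1$ and $b-1$.

The three companion matrices have dimension vector $\delta\in\Sigma_\xi$. By
Theorems~\ref{t:bertini} and~\ref{t:triple}, their classes contain two absolutely
irreducible solutions $(A_i)$ and $(A'_i)$ with different curves \eqref{e:curve}.
These solutions are not conjugate. Choose $X_1$ so that the first of the matrices
\[
\begin{pmatrix}A_i&X_i\\0&A'_i\end{pmatrix}
\]
has blocks of sizes $b+1$ and $b-1$ for $\mu$, and is a split extension at all other
eigenvalues, and take $X_2=X_3=0$. Adding $A_iY_i-Y_iA'_i$ to $X_i$ does not change
the conjugacy classes, and by Lemma~\ref{l:tangent} the $Y_i$ can be chosen to make
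the product equal to the identity. The direct sum with $m-2$ copies of $(A_i)$ is the
required solution.
\end{proof}

\end{document}
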